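\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bW}{\mathbf W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bk}{\overline k}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
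\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\numberwithin{equation}{section}

\begin{document}

\title[Crystalline periods and ramified torsion points]{Digits of crystalline periods and Coleman's conjecture on ramified torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Coleman's conjecture of 1987: a Galois-stable torsion packet on a curve of genus at least two is unramified at every absolutely unramified prime of good reduction with residue characteristic $p\geq 5$. We also obtain versions over a ramified base and for subschemes of semi-abelian schemes. The main ingredient is a property of crystalline periods. When they are expanded as Hahn series, the exponents below $1$ have only small digits in base $p$. For abelian varieties over an absolutely unramified base these digits are $0$ and $1$. The proof of this property uses Kisin's classification of crystalline representations.
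\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

\begin{itemize}
\item The prime $p$ is odd. The field $k$ is a complete discretely valued extension of $\QQ_p$, with perfect residue field $\kappa$, uniformizer $\pi$ and absolute ramification index $e$. Put $W=W(\kappa)$ and $k_0=W[1/p]$, and let $E$ be the minimal polynomial of $\pi$ over $k_0$.

\item We write $C$ for the completion of an algebraic closure $\bk$, and $C^\flat$ for its tilt. Valuations are normalized by $v(\pi)=1$. The valuation of a vector is the minimum of the valuations of its entries.

\item A $\bk$-point of a $k$-scheme is \emph{unramified} if it is fixed by the inertia group $I_k\subset\Gal(\bk/k)$, and \emph{ramified} otherwise.

\item Our statements are unaffected when $k$ is replaced by the completion of its maximal unramified extension. From \S\ref{sec.hahn} on, we therefore take $\kappa$ algebraically closed.
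\end{itemize}

\section{Introduction}

Let $X$ be a smooth proper geometrically connected curve of genus $g\geq2$ over a number field $F$. A \emph{torsion packet} is a class of $X(\overline F)$ for the relation ``$P-Q$ is torsion in the Jacobian''. Torsion packets are finite, by Raynaud's proof of the Manin--Mumford conjecture \cite{Ray83}. Coleman \cite{Col} conjectured that a torsion packet stable under $\Gal(\overline F/F)$ is unramified at a prime $\mathfrak p$ above $p$ as soon as $p\geq5$, $F$ is unramified at $\mathfrak p$, and $X$ has good reduction at $\mathfrak p$. The $p$-power torsion of the Jacobian is infinitely ramified at $\mathfrak p$, so the assertion is that the curve misses all of the ramified part.

Coleman proved his conjecture when $p>2g$, and when the reduction is ordinary or superspecial. His method is to compare the Newton polygons of abelian integrals on a residue disc. Further results on the ramification of torsion points on curves are due to Tamagawa \cite{Tam}, R\"ossler \cite{Ros} and Hoshi \cite{Hos}. The condition $p>2g$ is inherited by Buium's explicit Manin--Mumford bound \cite{Bui}, and conditions of the same kind appear in the recent work of Dogra and Pandit \cite{Dog,DP}. We prove the conjecture in general, and allow some ramification in the base.

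\begin{thm}[see Theorem \ref{thm.curve}]\label{intro.curve}
Let $X$ be a smooth proper geometrically connected curve of genus $g$ over $k$, with good reduction. Assume $g>e$ and $p>3e+1$. Let $P\in X(\bk)$ be such that $\sigma P-P$ is torsion in the Jacobian for all $\sigma\in I_k$. Then $P$ is unramified.
\end{thm}

For $e=1$ the hypotheses read $g\geq2$ and $p\geq5$, so this contains Coleman's conjecture. As a consequence, Buium's bound holds at every absolutely unramified prime of good reduction with $p\geq5$ (Corollary \ref{cor.buium}).

There is a statement in any dimension behind Theorem \ref{intro.curve}. Let $2\leq n<p$. A \emph{straight arc of length $n$} in a smooth commutative group over $\overline\kappa$ is a closed immersion of $\Spec\overline\kappa[s]/(s^n)$ under which every invariant differential pulls back to a constant multiple of $ds$. It is the analogue, to order $n-1$, of a translate of a one-parameter subgroup.

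\begin{thm}[see Theorem \ref{thm.arc}]\label{intro.arc}
Assume $e=1$. Let $\cX$ be a closed subscheme of a semi-abelian scheme $\cG$ over $\cO_k$. Suppose there is a ramified point $P\in\cX(\cO_{\bk})$ such that $\sigma P-P$ is torsion for all $\sigma\in I_k$. Then $\cX_{\overline\kappa}$ contains a straight arc of length $p-1$ through the reduction of $P$.
\end{thm}

The length $p-1$ is optimal, as the scheme of primitive $p$-th roots of unity in $\mathbb G_m$ shows.

Both theorems come from a property of crystalline periods. The crystalline comparison theorem, proved by Faltings \cite{Fal} and, for proper smooth formal schemes with coefficients over an absolutely unramified base, by Tan and Tong \cite{TT}, relates \'etale and crystalline cohomology by a matrix of periods in $B_{\cris}$. We ask what the entries of such a matrix look like. After embedding $C^\flat$ in a field of Hahn series, one can attach to each element of $B_{\cris}^+$ an expansion
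\[
\sum_{\alpha\in\QQ,\ 0\leq\alpha<1}c_\alpha\,[\pi^\flat]^{\alpha},\qquad c_\alpha\in W(\overline\kappa)[1/p].
\]

\begin{thm}[see Theorem \ref{thm.digits}]\label{intro.digits}
Let $D$ be a weakly admissible filtered $\varphi$-module over $k$ whose filtration jumps lie in $[0,h]$, with $eh\leq p-2$. Let $x\colon D\to B_{\cris}^+$ be a $k_0$-linear map compatible with Frobenius and filtrations. Then, for all $\eta\in D$, every exponent occurring in the expansion of $x(\eta)$ has a base $p$ expansion with digits at most $eh$.
\end{thm}

Bounds of this shape are classical for the characters of tame inertia on the semisimplified reduction of a crystalline representation (Raynaud \cite{Ray74}, Fontaine--Laffaille \cite{FL}). Those bounds concern exponents whose expansion is purely periodic. Theorem \ref{intro.digits} also covers exponents with $p$ in the denominator, and this is what lets us treat wildly ramified points. The use of Hahn series with Witt vector coefficients, and of conditions on the digits of exponents, to describe algebraic elements appears in the work of Poonen \cite{Poo} and Kedlaya \cite{Ked}.

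Here is the idea of the deduction when $e=1$. Let $t$ be the value of a local parameter at a ramified point $P$ as in Theorem \ref{intro.curve}. An abelian integral at $P$, truncated below degree $p$, is congruent to a crystalline period. A differential which does not vanish at the reduction of $P$ then shows that $v(t)$ has digits $0$ and $1$. Since $g\geq2$, some differential vanishes there to order one or two, so $2v(t)$ or $3v(t)$ also has digits $0$ and $1$. For $p\geq5$ this is impossible.

In \S\ref{sec.hahn} we study Frobenius equations in Hahn series, and in \S\ref{sec.periods} we combine this with Kisin's theory \cite{Kis} to prove Theorem \ref{intro.digits}. Section \ref{sec.formal} applies it to formal groups, through the description of their periods due to Fontaine and Colmez. The geometric theorems are proved in \S\ref{sec.geometry}. We do not treat curves with bad reduction, and we do not know whether the conditions of Theorem \ref{intro.curve} are optimal for $e>1$.

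\section{Frobenius equations in Hahn series}\label{sec.hahn}

\subsection{Hahn series and their digits}
Let $\bH$ be the field of series $\sum_{\alpha\in\QQ}c_\alpha u^\alpha$, with $c_\alpha\in\kappa$, whose support is well ordered. The valuation $v$ of a series is its least exponent. The field $\bH$ is complete and algebraically closed (see \cite{Poo}). Denote by $\bH^+$ its valuation ring and by $\varphi$ the $p$-th power map.

Let $\bW$ be the ring of series $\sum_{\alpha\in\QQ_{\geq0}}c_\alpha u^\alpha$, with $c_\alpha\in W$, whose reduction modulo $p^n$ has well ordered support for every $n$. It is $p$-adically complete and $p$-torsion free, and $\bW/p=\bH^+$ is perfect. Hence $\bW=W(\bH^+)$. The monomials $u^\alpha$ are Teichm\"uller elements, and Frobenius is given by
\[
\varphi\Bigl(\sum c_\alpha u^\alpha\Bigr)=\sum\varphi(c_\alpha)u^{p\alpha}.
\]
The ring $\bW$ contains $\fS:=W[[u]]$. For a rational $b>0$, the quotient $\bW/u^b$ consists of the series with exponents in $[0,b)$. It is again $p$-adically complete and $p$-torsion free.

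Fix an integer $r$ with $0\leq r\leq p-2$.

\begin{defn}
Let $\cD_r$ be the set of $\alpha\in\QQ_{\geq0}$ whose fractional part can be written as $\sum_{i\geq1}d_ip^{-i}$ with $d_i\in\{0,\ldots,r\}$. A series, or a vector of series, is \emph{$r$-restricted} if its support lies in $\cD_r$.
\end{defn}

Both $\cD_r$ and its complement in $\QQ_{\geq0}$ are stable under adding nonnegative integers, and $p\cD_r\subset\cD_r$. So the $r$-restricted series form a $\varphi$-stable $\kappa[[u]]$-submodule of $\bH^+$, and a $\varphi$-stable $\fS$-submodule of $\bW$. Moreover, for $\alpha\in\QQ_{\geq0}$,
\begin{equation}\label{eq.firstdigit}
\alpha\notin\cD_r\ \text{ and }\ p\alpha\in\cD_r\quad\Longrightarrow\quad p\alpha\geq r+1,
\end{equation}
because the first digit of the fractional part of such an $\alpha$ must exceed $r$.

\subsection{Equations of height $r$}
A matrix $B\in M_n(\kappa[[u]])$ has \emph{height at most $r$} if it is invertible over $\kappa((u))$ and $u^rB^{-1}\in M_n(\kappa[[u]])$. In that case
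\begin{equation}\label{eq.height}
v(X)\leq v(BX)\leq v(X)+r\qquad\text{for all }X\in\bH^n.
\end{equation}
Let $M_B$ be the \'etale $\varphi$-module over $\kappa((u))$ with basis $e_1,\ldots,e_n$ and $\varphi(e_i)=\sum_jB_{ij}e_j$. The solutions $X\in\bH^n$ of $\varphi(X)=BX$ are separable over $\kappa((u))$. They form the $n$-dimensional Galois representation over $\FF_p$ attached contravariantly to $M_B$, which is irreducible when $M_B$ is simple \cite[A.1]{Fon90}.

The first lemma is the familiar computation of tame inertia weights.

\begin{lemma}\label{lem.tame}
Assume that $B$ has height at most $r$ and that $M_B$ is simple. Then every nonzero solution $X\in\bH^n$ of $\varphi(X)=BX$ satisfies $v(X)\in\cD_r$.
\end{lemma}

\begin{proof}
Wild inertia is a normal pro-$p$ subgroup, so it acts trivially on an irreducible representation over $\FF_p$. The entries of $X$ therefore lie in $\kappa((u^{1/m}))$ for some $m$ prime to $p$. Write $X=\sum_\gamma X_\gamma$, where $\gamma$ runs through $\frac1m\ZZ/\ZZ$ and $X_\gamma$ has its exponents in the class $\gamma$. Multiplication by $p$ permutes these classes, so $\varphi(X_\gamma)=BX_{p\gamma}$.

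Choose $\gamma$ with $v(X_\gamma)=v(X)$. All the $X_{p^i\gamma}$ are nonzero, and their valuations $\alpha_i$ form a periodic sequence. The number $d_{i+1}=p\alpha_i-\alpha_{i+1}$ is an integer, and it lies in $[0,r]$ by \eqref{eq.height}. Hence $\alpha_0=\sum_{i\geq1}d_ip^{-i}\in\cD_r$.
\end{proof}

\begin{lemma}\label{lem.modp}
Let $B$ have height at most $r$, and let $X\in(\bH^+)^n$. If $\varphi(X)-BX$ is $r$-restricted, then so is $X$.
\end{lemma}

\begin{proof}
For $U\in\mathrm{GL}_n(\kappa[[u]])$, we may replace $X$ by $U^{-1}X$ and $B$ by $\varphi(U)^{-1}BU$. Intersect a Jordan--H\"older filtration of $M_B$ with the lattice spanned by the $e_i$, and choose an adapted basis of the lattice. Then $B$ becomes block triangular. Its diagonal blocks define simple $\varphi$-modules, and they have height at most $r$, since their inverses are the diagonal blocks of $B^{-1}$. In the equation for a given block, the contribution of the preceding blocks is $r$-restricted by induction. So we may assume that $M_B$ is simple.

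Write $X=X'+X''$, where $X'$ is supported in $\cD_r$ and $X''$ in its complement. The vector
\[
Z=\varphi(X'')-BX''
\]
is $r$-restricted, while $BX''$ has no exponent in $\cD_r$. Thus $Z$ is the part of $\varphi(X'')$ supported in $\cD_r$, and $BX''$ is the remaining part. By \eqref{eq.firstdigit}, we have $v(Z)\geq r+1$.

Suppose $X''\neq0$, and put $\alpha=v(X'')$, so that $\alpha\notin\cD_r$. By the last paragraph and \eqref{eq.height},
\[
p\alpha\leq v(BX'')\leq\alpha+r.
\]
Hence $\alpha\leq r/(p-1)<1$.

The map $Y\mapsto B^{-1}(Z+\varphi(Y))$ preserves the set $\{Y\in\bH^n:v(Y)\geq1\}$. It is a contraction there, because $ps-r\geq s+1$ for $s\geq1$. Let $Y$ be its fixed point. Then
\[
\varphi(X''+Y)=B(X''+Y),\qquad v(X''+Y)=\alpha.
\]
This contradicts Lemma \ref{lem.tame}.
\end{proof}

\begin{prop}\label{prop.witt}
Let $B\in M_n(\fS)$ be a matrix whose reduction modulo $p$ has height at most $r$, and let $X\in\bW^n$. If $\varphi(X)-BX$ is $r$-restricted, then so is $X$.
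\end{prop}

\begin{proof}
Subtracting the part of $X$ supported in $\cD_r$, we may assume that $X$ has no exponent in $\cD_r$, and we must show $X=0$. By Lemma \ref{lem.modp}, $X$ is divisible by $p$. The vector $X/p$ satisfies the same two assumptions as $X$. So $X$ is divisible by every power of $p$, and is zero.
\end{proof}

\section{Digits of crystalline periods}\label{sec.periods}

\subsection{The expansion map}
Choose a compatible system of $p$-power roots of $\pi$, and let $\pi^\flat\in\cO_{C^\flat}$ be the element it defines. The field $C^\flat$ is a completed algebraic closure of $\kappa((\pi^\flat))$. We can therefore fix an isometric $\kappa$-embedding $C^\flat\hookrightarrow\bH$ sending $\pi^\flat$ to $u$. It gives an injection of $\kappa$-algebras
\begin{equation}\label{eq.residual}
\cO_C/\pi\simeq\cO_{C^\flat}/\pi^\flat\hookrightarrow\bH^+/u,\qquad z\longmapsto\overline z,
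\end{equation}
which preserves valuations less than $1$. It also gives a $\varphi$-equivariant map $\Ainf=W(\cO_{C^\flat})\to\bW$. This is a map of $\fS$-algebras, where $u\in\fS$ acts on $\Ainf$ through $[\pi^\flat]$.

The kernel of $\theta\colon\Ainf\to\cO_C$ lies in $(p,[\pi^\flat])$, so its image in $\bW/u$ lies in the ideal $(p)$, which has divided powers. Hence $\Ainf\to\bW/u$ extends to $A_{\cris}$. Inverting $p$, we obtain a $p$-adically continuous homomorphism
\[
\rho\colon B_{\cris}^+\lra(\bW/u)[1/p].
\]
This is the expansion used in the introduction. Let $\cO\subset k_0[[u]]$ be the ring of functions on the open unit disc. For $G\in\cO$, the series $G([\pi^\flat])$ converges in $B_{\cris}^+$, and $\rho$ sends it to $G(0)$.

\subsection{The digit theorem}
Let $D$ be a weakly admissible filtered $\varphi$-module over $k$, with $\Fil^0D_k=D_k$ and $\Fil^{h+1}D_k=0$. We use the following result of Kisin \cite[\S\S1.2, 1.3, and Proposition 2.1.5 with its proof]{Kis}. There exist
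\begin{itemize}
\item a finite free $\fS$-module $\fM$ with a semilinear map $\varphi$, such that the cokernel of $\varphi^*\fM\to\fM$ is killed by $E(u)^h$, and
\item a $\varphi$-equivariant $k_0$-linear map $\xi\colon D\to\fM\otimes_{\fS}\cO$,
\end{itemize}
such that $f\mapsto(f\otimes1)\circ\xi$ is a bijection
\[
\Hom_{\fS,\varphi}(\fM,\Ainf)[1/p]\stackrel{\sim}{\lra}\Hom_{\varphi,\Fil}(D,B_{\cris}^+).
\]

\begin{thm}\label{thm.digits}
Assume $eh\leq p-2$. For all $x\in\Hom_{\varphi,\Fil}(D,B_{\cris}^+)$ and $\eta\in D$, the series $\rho(x(\eta))$ is $eh$-restricted.
\end{thm}

\begin{proof}
After multiplying $x$ by a power of $p$, we may assume that it comes from some $f\colon\fM\to\Ainf$. Choose a basis $(e_i)$ of $\fM$, and write $\varphi(e_i)=\sum_jB_{ij}e_j$. Since $E(u)\equiv u^e$ modulo $p$, the reduction of $B$ has height at most $eh$. The images $X_i\in\bW$ of the $f(e_i)$ satisfy $\varphi(X)=BX$, so they are $eh$-restricted by Proposition \ref{prop.witt}. If $\xi(\eta)=\sum_ie_i\otimes G_i$, then
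\[
\rho(x(\eta))=\sum_iG_i(0)X_i\quad\text{in }(\bW/u)[1/p].
\]
The theorem follows.
\end{proof}

\section{Division points of formal groups}\label{sec.formal}

In this section $e\leq p-2$. Let $G$ be a commutative formal group of finite height over $\cO_k$, with coordinates $X=(X_1,\ldots,X_d)$ and group law $\oplus$. A power series is \emph{bounded} if its coefficients are.

\subsection{A reminder on quasi-logarithms}
A \emph{quasi-logarithm} is a series $\lambda\in k[[X]]$ with $\lambda(0)=0$ such that $d\lambda$ and $\lambda(X\oplus Y)-\lambda(X)-\lambda(Y)$ are bounded. It is a \emph{logarithm} if the second series is zero. A logarithm is \emph{integral} if $d\lambda$ has coefficients in $\cO_k$. The map $\lambda\mapsto d\lambda$ identifies integral logarithms with invariant differentials on $G$.

We use the following standard facts (see \cite[Chapters III, IV]{Fon77}, \cite[\S5]{Kat} and \cite[\S6]{Fon82}). Let $M$ be the space of quasi-logarithms with coefficients in $k_0$, modulo bounded series. It carries the Frobenius $\lambda\mapsto\lambda^\varphi(X_1^p,\ldots,X_d^p)$, where $\lambda^\varphi$ is obtained by applying $\varphi$ to the coefficients. The space $M_k=M\otimes_{k_0}k$ consists of all quasi-logarithms modulo bounded series. The logarithms inject into $M_k$, and their image is $\Fil^1M_k$. With these structures, $M$ is the rational Dieudonn\'e module of $G$. It is weakly admissible, with jumps in $\{0,1\}$.

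If $d\lambda$ is integral and $I\neq0$ is a multi-index, then
\begin{equation}\label{eq.taylor}
|I|\cdot\partial^I\lambda/I!\in\cO_k[[X]].
\end{equation}
Indeed, each $I_j\,\partial^I\lambda/I!$ is zero or a divided derivative of $\partial_j\lambda$. In particular, the coefficients of $\lambda$ in degree $j$ lie in $j^{-1}\cO_k$.

Let $\lambda_1,\ldots,\lambda_d$ be the integral logarithms with $\lambda_i=X_i+\cdots$, and put $\log=(\lambda_1,\ldots,\lambda_d)$. The bound on the coefficients gives
\begin{equation}\label{eq.isometry}
v(\log Q)=v(Q)\qquad\text{for }Q\in G(\fm_{\bk})\text{ with }v(Q)>e/(p-1).
\end{equation}

\subsection{The periods of a point}
The construction below is Colmez's description of the period pairing \cite{Cz}, applied to the division points of an arbitrary point.

Put $\cA=\Ainf\otimes_W\cO_k$, $\cA_{\cris}=A_{\cris}\otimes_W\cO_k$ and $\bW_k=\bW\otimes_W\cO_k$, and extend $\theta$ and $\rho$ linearly. The ring $\cA$ is complete for the ideal $J=(\pi,[\pi^\flat])$. We have $\cA/J=\cO_C/\pi$, so $\ker(\theta)\subset J$. There is an integer $N$ with $J^N\subset p\cA_{\cris}$.

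Let $\lambda$ be a quasi-logarithm, and let $y\in\cA^d$ have topologically nilpotent entries. By \eqref{eq.taylor}, the series $\lambda(y)$ converges in $\cA_{\cris}[1/p]$. By Taylor's formula and \eqref{eq.taylor}, there is a constant $c$ depending only on $\lambda$ such that
\begin{equation}\label{eq.lifts}
\lambda(y)-\lambda(y')\in p^{-c}\cA_{\cris}\qquad\text{whenever }y\equiv y'\bmod J.
\end{equation}

Let $Q\in G(\fm_{\bk})$. Since $G$ has finite height, we can choose points $Q_n\in G(\fm_{\bk})$ with $Q_0=Q$ and $[p]Q_{n+1}=Q_n$. Choose $\widehat Q_n\in\Ainf^d$ with $\theta(\widehat Q_n)=Q_n$. We take for $\widehat Q_0$ a vector of Teichm\"uller elements.

\begin{lemma}\label{lem.period}
For every quasi-logarithm $\lambda$, the limit
\[
x(\lambda)=\lim_{n\to\infty}p^n\lambda(\widehat Q_n)
\]
exists in $\cA_{\cris}[1/p]$. The resulting map is the $k$-linear extension of a $\varphi$-equivariant map $x\colon M\to B_{\cris}^+$. If $\lambda$ is an integral logarithm, then $\theta(x(\lambda))=\lambda(Q)$ and
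\begin{equation}\label{eq.congruence}
\rho(x(\lambda))-\rho(\lambda(\widehat Q_0))\in\pi\,(\bW_k/u).
\end{equation}
\end{lemma}

\begin{proof}
The series $\lambda([p]X)-p\lambda(X)$ is bounded, and $[p]\widehat Q_{n+1}\equiv\widehat Q_n$ modulo $J$. By \eqref{eq.lifts}, the elements
\[
\delta_n=p\lambda(\widehat Q_{n+1})-\lambda(\widehat Q_n)
\]
lie in $p^{-c'}\cA_{\cris}$ for some $c'$ independent of $n$. So the limit exists, and it equals $\lambda(\widehat Q_0)+\sum_{n\geq0}p^n\delta_n$. It is zero when $\lambda$ is bounded.

If $\lambda$ has coefficients in $k_0$, then $x(\lambda)\in B_{\cris}^+$ and $\varphi(\lambda(\widehat Q_n))=\lambda^\varphi(\varphi(\widehat Q_n))$. Entry by entry, $\varphi(\widehat Q_n)\equiv\widehat Q_n^{\,p}$ modulo $p$. Applying \eqref{eq.lifts} to $\lambda^\varphi$, for which only the boundedness of $d\lambda^\varphi$ is needed, we see that $x$ commutes with $\varphi$.

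Let $\lambda$ be an integral logarithm. Then $p^n\lambda(Q_n)=\lambda(Q)$, which gives the value of $\theta(x(\lambda))$. Also $\delta_n=\lambda([p]\widehat Q_{n+1}\ominus\widehat Q_n)$. The argument has its entries in $\ker(\theta)\subset J$, and $\rho(J)\subset\pi(\bW_k/u)$. Since $e\leq p-1$, we have $\pi^j/j\in\pi\cO_k$ for all $j\geq1$. Hence $\rho(\delta_n)\in\pi(\bW_k/u)$ for all $n$, and \eqref{eq.congruence} follows.
\end{proof}

\subsection{Truncated logarithms}
For an integral logarithm $\lambda$, let $\lambda^{<p}$ be the sum of its terms of degree less than $p$. This polynomial has coefficients in $\cO_k$. We denote its reduction by $\overline\lambda\in\kappa[X]$. For $Q\in G(\fm_{\bk})$, let $\overline Q\in(\bH^+/u)^d$ be its image under \eqref{eq.residual}.

\begin{prop}\label{prop.truncated}
Let $Q\in G(\fm_{\bk})$ be a nonzero point with $\log Q\in k^d$. Let $b$ be a rational number with $0<b\leq\min(1,p\,v(Q))$. Then $\overline\lambda(\overline Q)$ is $e$-restricted modulo $u^b$, for every integral logarithm $\lambda$.
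\end{prop}

\begin{proof}
Put $D=M\oplus k_0\mathbf 1$, with $\varphi(\mathbf 1)=\mathbf 1$. Define a filtration with jumps in $\{0,1\}$ by
\[
\Fil^1D_k=\{\lambda-\lambda(Q)\mathbf 1:\ \lambda\text{ a logarithm}\}.
\]
This makes sense because $\log Q\in k^d$. The filtered $\varphi$-module $D$ is an extension of $M$ by the unit object, so it is weakly admissible. Extend the map $x$ of Lemma \ref{lem.period} by $x(\mathbf 1)=1$. By that lemma, $x\in\Hom_{\varphi,\Fil}(D,B_{\cris}^+)$. Theorem \ref{thm.digits} with $h=1$, followed by extension of scalars to $k$, shows that $\rho(x(\lambda))$ is $e$-restricted.

The entries of $\widehat Q_0$ are Teichm\"uller elements, so their images in $\bW$ are divisible by $u^{v(Q)}$. As $b\leq p\,v(Q)$, the terms of $\lambda(\widehat Q_0)$ of degree at least $p$ vanish in $(\bW_k/u^b)[1/p]$. By \eqref{eq.congruence}, the image of $\rho(x(\lambda))$ in this ring lies in $\bW_k/u^b$, and it is congruent to $\lambda^{<p}(\widehat Q_0)$ modulo $\pi$. Its reduction modulo $\pi$ is therefore $\overline\lambda(\overline Q)\in\bH^+/u^b$. Reduction does not enlarge the support.
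\end{proof}

\begin{cor}\label{cor.window}
Let $Q\in G(\fm_{\bk})$ be a ramified point such that $\sigma Q\ominus Q$ is torsion for all $\sigma\in I_k$. Then there is a rational number $b\in(0,1]$ such that the interval
\[
\Delta=\Bigl[\frac bp,\ \frac{eb}{p-1}\Bigr]
\]
contains $v(Q)$, and contains the support of $\overline\lambda(\overline Q)$ modulo $u^b$ for every integral logarithm $\lambda$.
\end{cor}

\begin{proof}
Since $\kappa$ is algebraically closed, $I_k=\Gal(\bk/k)$. The vector $\log Q$ is fixed by this group, so it lies in $k^d$. Put $a=v(Q)$. For some $\sigma$, the point $\sigma Q\ominus Q$ is nonzero with zero logarithm. Its valuation is at least $a$, so \eqref{eq.isometry} gives $a\leq e/(p-1)<1$.

Let $m\geq1$ be the integer with $p^{-m}\leq a<p^{1-m}$, and put $b=p^{1-m}$. Then $b\leq\min(1,pa)$. An element of $\cD_e$ less than $b$ has its first $m-1$ digits equal to zero, so it is at most $eb/(p-1)$. By Proposition \ref{prop.truncated}, the support of $\overline\lambda(\overline Q)$ modulo $u^b$ lies in $\cD_e\cap[a,b)\subset\Delta$. Finally, one of the $\overline\lambda_i(\overline Q)$ has valuation exactly $a$, so $a\in\Delta$.
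\end{proof}

\section{Ramified torsion points}\label{sec.geometry}

\subsection{Curves}
Let $y$ be a point of a smooth proper connected curve of genus $g$ over $\kappa$. Recall that $n\geq1$ is a \emph{gap} at $y$ if some regular differential vanishes at $y$ to order exactly $n-1$. By Riemann--Roch, there are $g$ gaps, and the other positive integers are the pole orders of functions regular away from $y$. In particular, the non-gaps are closed under addition.

\begin{thm}\label{thm.curve}
Let $\cX$ be a smooth proper curve over $\cO_k$, with geometrically connected fibers of genus $g$. Assume $g>e$ and $p>3e+1$. Let $P\in\cX(\bk)$ be such that $\sigma P-P$ is torsion in the Jacobian for all $\sigma\in I_k$. Then $P$ is unramified.
\end{thm}

\begin{proof}
Suppose that $P$ is ramified. Let $y\in\cX(\kappa)$ be its reduction. Choose a lift $P_0\in\cX(\cO_k)$ of $y$ and a formal parameter $T$ along $P_0$, and put $t=T(P)$. Let $G$ be the formal group of the Jacobian. The Abel--Jacobi embedding based at $P_0$ is given near $y$ by a vector $\gamma(T)\in(T\cO_k[[T]])^g$, with $\gamma'(0)\neq0$ modulo $\pi$. The point $Q=\gamma(t)$ satisfies the hypotheses of Corollary \ref{cor.window}, and $v(Q)=v(t)$. Let $b$ be as in that corollary, and put $c=p\,v(t)/b$. Then
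\[
1\leq c\leq\frac{ep}{p-1}<e+1.
\]

We claim that there is a gap $n$ at $y$ with
\begin{equation}\label{eq.gap}
e+1\leq nc<p.
\end{equation}
Let $n_0=\lceil(e+1)/c\rceil$, so that $2\leq n_0\leq e+1$. If $[n_0,2n_0-1]$ contained no gap, then every integer $\geq n_0$ would be a non-gap, and we would have $g\leq n_0-1\leq e$. So there is a gap $n$ in this interval, and $nc\geq e+1$. If $n_0=2$, then
\[
nc\leq3c\leq\frac{3ep}{p-1}<p.
\]
If $n_0\geq3$, then
\[
nc\leq\tfrac52(n_0-1)c<\tfrac52(e+1)\leq3e+2\leq p.
\]
This proves the claim. Note that $n<p$, because $c\geq1$.

Choose $\omega\in H^0(\cX,\Omega^1_{\cX/\cO_k})$ whose reduction vanishes to order $n-1$ at $y$. It is the pullback of an invariant differential on the Jacobian, and we let $\lambda$ be the corresponding integral logarithm of $G$. We have
\[
\lambda^{<p}(\gamma(T))\equiv\lambda(\gamma(T))=\int_0^T\omega\pmod{T^p}.
\]
Since $n<p$, the reduction of $\lambda^{<p}(\gamma(T))$ in $\kappa[[T]]$ has order exactly $n$. Moreover $n\,v(t)=ncb/p<b$. Hence $n\,v(t)$ lies in the support of $\overline\lambda(\overline Q)$ modulo $u^b$. Corollary \ref{cor.window} now gives $nc\leq ep/(p-1)<e+1$, which contradicts \eqref{eq.gap}.
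\end{proof}

\begin{cor}[Coleman's conjecture]\label{cor.coleman}
Let $X$ be a smooth proper geometrically connected curve of genus $g\geq2$ over a number field $F$. Let $\mathfrak p$ be a prime of $F$ above $p\geq5$, at which $F$ is unramified and $X$ has good reduction. If a torsion packet $\Sigma\subset X(\overline F)$ is stable under $\Gal(\overline F/F)$, then $F(\Sigma)/F$ is unramified at $\mathfrak p$.
\end{cor}

\begin{proof}
For $P\in\Sigma$, all the differences $\sigma P-P$ are torsion. Apply Theorem \ref{thm.curve} with $e=1$.
\end{proof}

\begin{cor}\label{cor.buium}
Let $X$, $F$ and $\mathfrak p$ be as in Corollary \ref{cor.coleman}, and embed $X$ in its Jacobian by an $F$-rational point. Then the number of torsion points in $X(\overline F)$ is at most
\[
p^{4g}\,3^g\,\bigl(p(2g-2)+6g\bigr)\,g!.
\]
\end{cor}

\begin{proof}
Buium \cite[Theorem 1.11]{Bui} proves this bound for the $W(\overline{\FF}_p)$-valued torsion points of a smooth proper pointed curve of genus $g\geq2$ over $W(\overline{\FF}_p)$. By Corollary \ref{cor.coleman}, there are no other torsion points.
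\end{proof}

\subsection{Subschemes of semi-abelian schemes}
Let $\cG$ be a semi-abelian scheme over $\cO_k$. Its formal group $G$ has finite height. The polynomials $Y_i=\overline\lambda_i$ form a system of coordinates on $G_\kappa$, and the $dY_i$ agree with a basis of invariant differentials up to terms of degree at least $p-1$. So, for $2\leq n<p$, the straight arcs of length $n$ through the origin are exactly the maps
\[
Y=sw\bmod s^n,\qquad w\in\kappa^d\smallsetminus\{0\}.
\]

\begin{thm}\label{thm.arc}
Assume $e=1$, and let $\cX\subset\cG$ be a closed subscheme. Let $P\in\cX(\cO_{\bk})$ be a ramified point such that $\sigma P-P$ is torsion for all $\sigma\in I_k$. Then $\cX_\kappa$ contains a straight arc of length $p-1$ through the reduction of $P$.
\end{thm}

\begin{proof}
The reduction of $P$ lifts to $\cG(\cO_k)$. Translating by this lift, we may assume that $P\in G(\fm_{\bk})$. Apply Corollary \ref{cor.window} to $P$. Modulo $u^b$, the coordinate vector $Y(\overline P)$ is represented by a nonzero vector $\ell\in(\bH^+)^d$ supported in $[b/p,\,b/(p-1)]$. Let $w\in\kappa^d\smallsetminus\{0\}$ be its leading coefficient.

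Let $f\in\kappa[[Y]]$ belong to the ideal of $\cX_\kappa$, and write $f=\sum_{j\geq1}f_j$ with $f_j$ homogeneous of degree $j$. Since $P$ lies on $\cX$, we have $\sum_jf_j(\ell)\equiv0$ modulo $u^b$. The series $f_j(\ell)$ is supported in
\[
\Delta_j=\Bigl[\frac{jb}{p},\ \frac{jb}{p-1}\Bigr].
\]
For $j\leq p-2$, we have $j/(p-1)<(j+1)/p<1$. Thus each of $\Delta_1,\ldots,\Delta_{p-2}$ lies in $[0,b)$ and is disjoint from all the other $\Delta_i$. It follows that $f_j(\ell)=0$, and hence $f_j(w)=0$, for $j\leq p-2$. So $f(sw)\equiv0$ modulo $s^{p-1}$ for every such $f$, as required.
\end{proof}

\begin{rk}
Suppose that $\cX_\kappa$ is smooth and $p\geq5$. A straight arc of length $3$ in $\cX_\kappa$ has a tangent vector $w$ at which the second fundamental form of $\cX_\kappa\subset\cG_\kappa$, viewed as a quadratic map to the normal space, vanishes. If there is no such $w\neq0$, Theorem \ref{thm.arc} gives the conclusion of Coleman's conjecture for $\cX$, whatever its dimension.
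\end{rk}

\begin{cor}
Let $A$ be an abelian variety over a number field $F$. Let $X\subset A$ be a closed subvariety which contains, over $\overline F$, no translate of a nonzero abelian subvariety. For all but finitely many primes $\mathfrak p$ of $F$, every point of $X(\overline{F_{\mathfrak p}})$ with a nonzero multiple that is unramified is itself unramified.
\end{cor}

\begin{proof}
For $n\geq2$, let $Z_n\subset X\times\mathbb P(\Lie A)$ be the closed set of pairs $(y,[w])$ such that the arc $y+\exp(sw)$ modulo $s^n$ lies in $X$. The Zariski closure of a formal one-parameter subgroup is an algebraic subgroup of positive dimension. So the decreasing sequence $(Z_n)$ has no common $\overline F$-point, and by noetherianity some $Z_n$ is empty.

The data defining this $Z_n$ extend over $\cO_F[1/N]$ for a suitable multiple $N$ of $n!$. After enlarging $N$, the extension of $Z_n$ is empty too. For $\mathfrak p\nmid N$, the reduction of $X$ then contains no straight arc of length $n$, hence none of length $p-1\geq n$. If a multiple of $P$ is unramified, then $\sigma P-P$ is torsion for all $\sigma$ in inertia. We conclude by Theorem \ref{thm.arc} at those $\mathfrak p\nmid N$ where $F$ is unramified.
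\end{proof}

\end{document}
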